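\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\mathbf E}
\DeclareMathOperator{\rk}{rk}

\title[Linear spaces on intersections of two quadrics]{The Hasse principle for linear spaces on intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field and $X\subset\P^n_k$ a smooth complete intersection of two quadrics. For every $r$ and every $n\geq 2r+8$, we prove the Hasse principle for linear spaces of dimension $r$ on $X$. In this range only the real places matter, and the bound $2r+8$ is the best possible for that statement. We deduce the result from an isotropy theorem for quadratic forms of rank at least $9$ over $k(t)$. The same theorem shows that $k(t)$ has $u$-invariant $8$ when $k$ is totally imaginary. The proof applies the circle method to a singular system of quadrics, by means of a mean value estimate for Hankel forms.
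\end{abstract}

\maketitle

\section{Introduction}

\subsection{The context}

Let $k$ be a number field and $X\subset\P^n_k$ a smooth complete intersection of two quadrics. Let $F_r(X)$ be the variety of linear spaces of dimension $r$ in $X$. For $n\geq 2r+2$ it is smooth of dimension $(r+1)(n-2r-2)$, and for smaller $n$ it is empty \cite[Prop.~2.14]{CT24}. It is a Fano variety for $n\geq 2r+4$. Colliot-Th\'el\`ene's conjecture on rationally connected varieties leads one to expect the Hasse principle for $F_r(X)$ as soon as $n\geq 2r+5$.

The case $r=0$ is that of rational points. In 1987, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSaSD87} proved the Hasse principle for $n\geq 8$.

In 2018, Heath-Brown \cite{HB18} settled the case $n=7$. Colliot-Th\'el\`ene \cite{CT24} gave a second proof. His paper also studies the linear spaces on $X$ over finite, local and global fields, and ends with the question of a Hasse principle for lines.

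In 2026, Wei \cite{We26} settled the case $n=6$. For $n=5$, Wittenberg \cite{Wi07} and Morgan and Skorobogatov \cite{MS24} have results conditional on the finiteness of Tate--Shafarevich groups, and in the first case also on Schinzel's hypothesis.

For $r=1$, Browning, Chan and Rome \cite[Prop.~2.11]{BCR26} proved in 2026 the Hasse principle for $n\geq 10$.

For larger $r$, one may try to construct a linear space one point at a time. The spaces of dimension $r$ in $X$ containing a general one of dimension $r-1$ form an intersection of two quadrics in $\P^{n-3r}$. Each new dimension thus costs three variables, whereas the geometry requires two. Whatever is known about rational points, this method leads only to ranges of the form $n\geq 3r+c$.

\subsection{Main results}

We extend the Hasse principle from points to linear spaces of any dimension, at the cost of two variables per dimension.

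\begin{thm}\label{main}
Let $k$ be a number field, let $r\geq0$ and $n\geq 2r+8$, and let $X\subset\P^n_k$ be a smooth complete intersection of two quadrics. The Hasse principle holds for $F_r(X)$. More precisely, if $X$ contains a $\P^r_{k_v}$ for every real place $v$ of $k$, then $X$ contains a $\P^r_k$.
\end{thm}

The second assertion fails for $n=2r+7$, for every $k$ and every $r$ (Proposition \ref{sharp}). As for the Hasse principle, the theorem covers the expected range except for the three values $n=2r+5$, $2r+6$, $2r+7$. We do not reach these. In particular, for $r=0$ and $r=1$ we only recover the bounds of \cite{CTSaSD87} and \cite{BCR26}. The gain lies in the dependence on $r$.

By a theorem of Amer, Theorem \ref{main} is a statement on quadratic forms over $k(t)$. We deduce it from the following result.

\begin{thm}\label{isotropy}
Let $k$ be a number field and $q$ a nondegenerate quadratic form of rank $m\geq9$ over $k(t)$. Assume:

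(a) $q$ is isotropic over the completion of $k(t)$ at every closed point of $\P^1_k$.

(b) For every real place $v$, the form $q$ is isotropic over $k_v(t)$, and its specialisation at $t=\lambda$ contains two hyperbolic planes for infinitely many $\lambda\in k_v$.

Then $q$ is isotropic over $k(t)$.
\end{thm}

Recall that the $u$-invariant of a field is the supremum of the ranks of its anisotropic quadratic forms.

\begin{thm}\label{uinv}
Let $k$ be a totally imaginary number field.

(i) We have $u(k(t))=8$.

(ii) Every function field in one variable over $k$ has finite $u$-invariant.

(iii) For $n\geq 2r+8$, every intersection of two quadrics in $\P^n_k$, smooth or not, contains a $\P^r_k$.
\end{thm}

Lieblich, Parimala and Suresh \cite{LPS14} obtained (ii) under Colliot-Th\'el\`ene's conjecture on zero-cycles. To our knowledge, even the finiteness of $u(k(t))$ was not known unconditionally. The analogue of (i) over a $p$-adic field is due to Parimala and Suresh \cite{PS10} for $p\neq2$ and to Leep \cite{Le13} in general.

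\subsection{Structure of the article}

We look for a zero of $q$ whose coordinates are polynomials of a fixed large degree. Their coefficients must satisfy a system of $R$ quadratic equations in about $mR/2$ unknowns. This is the device of Tsen and Lang, used over $p$-adic fields in \cite{Le13}. We solve the system by the circle method. Birch's theorem \cite{Bi62} would require a number of variables quadratic in $R$. The results of Rydin Myerson \cite{RM18} and of Kim and Yeon \cite{KY26} on smooth complete intersections do not apply either. Indeed, our system is very singular: evaluation at any point of $\P^1$ gives a linear combination of the equations which has rank at most $m$.

In \S\ref{prelim} we recall known statements, collect some properties of bilinear exponential sums, and reduce the Hasse principle for a system of quadrics to a mean value estimate.

This estimate is proved in \S\ref{mean}, which is the heart of the paper. We turn the combinations of low rank to our advantage, and integrate them out one closed point of $\P^1$ at a time. Each step uses Parseval's identity and the divisor bound, as in Hua's lemma.

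In \S\ref{forms} we construct nonsingular local zeros and prove Theorems \ref{isotropy} and \ref{uinv}. In \S\ref{pencils} we return to intersections of two quadrics.

\subsection{Notation}

We write $H$ for the hyperbolic plane, and say that a form contains $rH$ if its Witt index is at least $r$. The bilinear form $\langle\ ,\ \rangle$ attached to $q$ satisfies $\langle x,x\rangle=q(x)$. A zero of a system of forms is \emph{nonsingular} if the differential of the system is surjective there.

We put $\e(z)=\exp(2\pi iz)$. On $\R^a$, we write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the distance to $\Z^a$. The real number $B\geq2$ tends to infinity, and $\eps>0$ is arbitrarily small and may change from line to line. Implied constants never depend on $B$, nor on any datum with values in $\R/\Z$. They may depend on everything else. Compact groups carry the Haar measure of mass $1$.

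\section{Reminders and preliminaries}\label{prelim}

\subsection{Some known statements}

\begin{prop}[Amer, see {\cite[Prop.~2.3]{CT24}}]\label{amer}
Let $f,g$ be quadratic forms in $n+1$ variables over a field $F$ of characteristic zero. The variety $f=g=0$ contains a $\P^r_F$ if and only if $f+tg$ vanishes on a $\P^r_{F(t)}$.
\end{prop}

\begin{prop}[{\cite[Prop.~2.6, Prop.~2.24 and Appendix]{CT24}}]\label{pencil}
Suppose that $f=g=0$ defines a smooth complete intersection $X\subset\P^n_F$.

(i) The generic form of the pencil has rank $n+1$. Every singular form of the pencil has rank $n$, and its vertex does not lie on $X$.

(ii) (Mordell) If $F=\R$, some nondegenerate form of the pencil contains $\lfloor (n+1)/2\rfloor H$.
\end{prop}

\begin{thm}\label{padic}
Let $F$ be a $p$-adic field.

(i) (Heath-Brown \cite{HB10}) If the residue field has at least $(2R)^R$ elements, any $R$ quadratic forms over $F$ in more than $4R$ variables have a common nontrivial zero.

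(ii) (Leep \cite{Le13}) Every quadratic form of rank at least $9$ over $F(t)$ is isotropic.
\end{thm}

\subsection{A preparatory lemma}

Let $L$ be a free $\Z$-module of finite rank, identified with $\Z^{\rk L}$ by a choice of basis. For a bounded function $\Phi$ on $L$, put
$$\Av_{x\in L}\Phi(x)=B^{-\rk L}\sum_{x\in L}\exp(-\pi|x|^2/B^2)\,\Phi(x).$$
For a bilinear map $h:L\times L'\to\R/\Z$, put
$$\nu(h)=\Av_{x\in L}\Av_{y\in L'}\,\e(h(x,y)).$$
This number is unchanged when $h$ is transposed or replaced by $-h$. It is multiplicative in orthogonal direct sums.

\begin{lemma}\label{nu}
(i) We have $0<\nu(h)\ll1$.

(ii) For fixed homomorphisms $\iota:M\to L$ and $\iota':M'\to L'$, we have $\nu(h)\ll\nu(h\circ(\iota\times\iota'))$. In particular, a change of bases multiplies $\nu(h)$ by a factor $\asymp1$.

(iii) For any homomorphisms $\chi:L\to\R/\Z$ and $\chi':L'\to\R/\Z$, we have
$$|\Av_{x\in L}\Av_{y\in L'}\,\e(h(x,y)+\chi(x)+\chi'(y))|\leq\nu(h).$$

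(iv) Let $\varphi$ be a real quadratic form on $L$, taken modulo $\Z$, and let $h(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. Then $|\Av_{x\in L}\,\e(\varphi(x))|^2\ll\nu(h)$.
\end{lemma}

\begin{proof}
Let $\Lambda_h$ be the lattice of vectors $(x/B,B\xi)$, where $x\in L$ and $\xi\in\R^{\rk L'}$ lifts $h(x,\cdot)$. Poisson summation in $y$ gives
$$\nu(h)=B^{-\rk L}\sum_{z\in\Lambda_h}\exp(-\pi|z|^2).$$
By taking differences, one sees that any ball of radius $\rho/2$ contains at most as many points of a lattice as the ball of radius $\rho$ centred at $0$. So, for fixed $c,\rho>0$, the sum of $\exp(-c|z|^2)$ over a lattice of given rank is comparable to the number of its points with $|z|\leq\rho$, uniformly in the lattice. For any fixed $C>0$ we thus have
$$\nu(h)\asymp B^{-\rk L}\,\#\{x\in L:\ |x|\leq B,\ \|h(x,\cdot)\|\leq C/B\}.$$
This gives (i). It also gives (ii) when $\iota$ is the identity, and the general case follows by transposition.

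For (iii), Poisson summation in $y$ and the triangle inequality lead to the same Gaussian sum, taken over a translate of $\Lambda_h$. This is at most the sum over $\Lambda_h$, because the Fourier transform of a Gaussian is positive.

For (iv), the square of the absolute value equals
$$B^{-2\rk L}\sum_x\exp\Big(-\frac{\pi|x|^2}{2B^2}\Big)\e(\varphi(x))\sum_y\exp\Big(-\frac{2\pi|y+x/2|^2}{B^2}\Big)\e(h(x,y)).$$
By Poisson summation in $y$, this is $\ll B^{-\rk L}\sum_{z\in\Lambda_h}\exp(-\pi|z|^2/2)\ll\nu(h)$.
\end{proof}

\subsection{Local-global principle: a criterion}

The following form of the circle method makes no assumption on the singular locus. The treatment of the major arcs is the classical one \cite{Bi62}.

\begin{prop}\label{circle}
Let $\mathbf q:\Z^s\to\Z^R$ be a system of quadratic forms with $s>2R$. For $\alpha\in(\R/\Z)^R$, put $S(\alpha)=\Av_{x\in\Z^s}\,\e(\alpha\cdot\mathbf q(x))$. Suppose that for some $0<\theta<1$ we have
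\begin{equation}\label{hyp}
\int|S(\alpha)|^\theta\,d\alpha\ll B^{-2R+\eps}.
\end{equation}
If $\mathbf q$ has a nonsingular zero over $\R$ and over every $\Q_p$, then it has a nontrivial zero over $\Q$.
\end{prop}

\begin{proof}
As there is a nonsingular zero, the forms are linearly independent. So a fixed nonzero integer multiple of $\alpha$ is an integral linear function of the entries $h_{ij}$ of the polar matrix of $\alpha\cdot\mathbf q$.

For $\rho\in(\Q/\Z)^R$ of order $c$ and $\gamma\in\R^R$, put
$$G(\rho)=c^{-s}\sum_{x\bmod c}\e(\rho\cdot\mathbf q(x)),\qquad I(\gamma)=\int_{\R^s}\exp(-\pi|x|^2)\,\e(\gamma\cdot\mathbf q(x))\,dx.$$
The polar matrix of $\rho\cdot\mathbf q$ has order $\gg c$ modulo $\Z$, and that of $\gamma\cdot\mathbf q$ has norm $\gg|\gamma|$. The usual estimates for Gauss sums and Gaussian integrals give
\begin{equation}\label{decay}
G(\rho)\ll c^{-1/2},\qquad I(\gamma)\ll(1+|\gamma|)^{-1/2}.
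\end{equation}

Let $Q=B^\eta$, where $\eta>0$ is so small that $Q^{2R+1}(Q^2/B)^\theta$ tends to $0$. Let $\mathfrak M$ be the set of $\alpha=\rho+\gamma/B^2$ with $c\leq Q$ and $|\gamma|\leq Q$. For large $B$ this representation is unique, and $\mathfrak M$ has measure $\ll Q^{2R+1}B^{-2R}$. Splitting into classes modulo $c$ and replacing sums by integrals, we find on $\mathfrak M$
\begin{equation}\label{major}
S(\alpha)=G(\rho)I(\gamma)+O(Q^2/B).
\end{equation}
Together with \eqref{hyp}, this yields
$$\sum_{\rho:\ c\leq Q}|G(\rho)|^\theta\cdot\int_{|\gamma|\leq Q}|I(\gamma)|^\theta\,d\gamma\ll Q^\eps.$$
Both factors are $\gg1$, so both are $\ll Q^\eps$. By \eqref{decay} and a dyadic decomposition, $\mathfrak S=\sum_\rho G(\rho)$ and $\mathfrak I=\int I(\gamma)\,d\gamma$ converge absolutely.

Suppose that $|S(\alpha)|\geq B^{-\sigma}$, with $\sigma>0$ small. By Lemma \ref{nu} (iv) and (ii), each entry $h_{ij}$, viewed as a bilinear map on $\Z\times\Z$, satisfies $\nu(h_{ij})\gg B^{-2\sigma}$. The plane lattice $\Lambda_{h_{ij}}$ has covolume $1$ and has $\gg B^{1-2\sigma}$ points in the unit disc. It therefore has a nonzero vector of length $\ll B^{2\sigma-1}$. This gives an integer $0<c_{ij}\ll B^{2\sigma}$ with $\|c_{ij}h_{ij}\|\ll B^{2\sigma-2}$. If $\sigma$ is small enough in terms of $s$ and $\eta$, the first paragraph now shows that $\alpha\in\mathfrak M$ for large $B$.

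By \eqref{hyp}, the integral of $|S|$ outside $\mathfrak M$ is thus $\ll B^{-2R-\sigma(1-\theta)+\eps}$. With \eqref{major} we obtain
$$\sum_{x\in\Z^s,\ \mathbf q(x)=0}\exp(-\pi|x|^2/B^2)=B^s\int S(\alpha)\,d\alpha=(\mathfrak S\mathfrak I+o(1))B^{s-2R}.$$
The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities, which are positive by Hensel's lemma. By Fourier inversion, the image of the Gaussian measure under $\mathbf q$ has a continuous density, whose value at $0$ is $\mathfrak I$. This value is positive by the implicit function theorem at a nonsingular real zero. The left-hand side therefore tends to infinity, while $x=0$ contributes $1$.
\end{proof}

\section{A mean value estimate for Hankel forms}\label{mean}

Let $k$ be a number field, and put $Y=B^{[k:\Q]}$. In this section, a \emph{binary form} is a homogeneous polynomial in $T_0,T_1$ with coefficients in the ring of integers of $k$. The words irreducible, coprime and squarefree refer to $k[T_0,T_1]$.

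Let $P_N$ be the $\Z$-module of binary forms of degree $N$, with $P_N=0$ for $N<0$. Let $\T_N=\operatorname{Hom}(P_N,\R/\Z)$. A nonzero binary form $g$ defines a surjective homomorphism
$$\T_N\to\T_{N-\deg g},\qquad\alpha\mapsto g\alpha,\qquad (g\alpha)(x)=\alpha(gx).$$
We denote its kernel by $K_g$, the degree $N$ being understood. There are exact sequences
\begin{equation}\label{kernels}
0\to K_g\to K_{gg'}\xrightarrow{\ g\ }K_{g'}\to0.
\end{equation}
For $\alpha\in\T_N$, we write $\nu(\alpha)$ for the value of $\nu$ on the Hankel form
$$P_{\lfloor N/2\rfloor}\times P_{\lceil N/2\rceil}\to\R/\Z,\qquad(x,y)\mapsto\alpha(xy).$$
If $N<0$ we put $\nu(\alpha)=1$.

\begin{lemma}\label{mono}
For a fixed nonzero binary form $g$, we have $\nu(\alpha)\ll\nu(g\alpha)$.
\end{lemma}

\begin{proof}
Let $c=\deg g$. By Lemma \ref{nu} (i) and (ii) we may assume $1\leq c\leq N$. Let $a,b$ be the floor and the ceiling of $N/2$, and $a',b'$ those of $(N-c)/2$. On $P_a\oplus P_b$, the bilinear form $\alpha(x_1y_2-x_2y_1)$ has $\nu$ equal to $\nu(\alpha)^2$.

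Since $(a-a')+(b-a')\leq c+1$, every monomial of degree $c$ is divisible by $T_0^{a-a'}$ or by $T_1^{b-a'}$. So $g$ is the determinant of a matrix
$$\begin{pmatrix}T_0^{a-a'}&g_1\\ T_1^{b-a'}&g_2\end{pmatrix},\qquad g_1\in P_{a-b'},\quad g_2\in P_{b-b'}.$$
This matrix maps $P_{a'}\oplus P_{b'}$ to $P_a\oplus P_b$. It pulls the above bilinear form back to $(g\alpha)(x_1y_2-x_2y_1)$. Lemma \ref{nu} (ii) gives $\nu(\alpha)^2\ll\nu(g\alpha)^2$.
\end{proof}

\begin{lemma}\label{step}
Let $p$ be an irreducible binary form and $g$ a binary form coprime to $p$. If $N-\deg g\geq2\deg p-2$, then for $\alpha\in\T_N$ we have
$$\int_{K_p}\nu(g(\alpha+\tau))^2\,d\tau\ll Y^{-2\deg p+\eps}\,\nu(p^2g\alpha)^2.$$
\end{lemma}

\begin{proof}
The right-hand side is invariant under translation of $\alpha$ by $K_p$. It is therefore enough to integrate over the identity component $K_p^0$. Let $k_p$ be the field of definition of a root of $p$. Evaluation at fixed homogeneous coordinates of this root maps $P_N$ onto a lattice in $k_p$, and $K_p^0$ is the Pontryagin dual of that lattice. As $g$ does not vanish at the root, it maps $K_p^0\subset\T_N$ onto $K_p^0\subset\T_{N-\deg g}$. We may thus assume $g=1$.

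Write $P_{\lfloor N/2\rfloor}=L_0\oplus L_1$ and $P_{\lceil N/2\rceil}=L_0'\oplus L_1'$, where $L_0$ and $L_0'$ consist of the forms vanishing at the root. Evaluation identifies $L_1$ and $L_1'$ with lattices of full rank in $k_p$, because $\lfloor N/2\rfloor\geq\deg p-1$. By Lemma \ref{nu} (ii) we may use bases adapted to these decompositions. For $\tau\in K_p^0$ we then have
$$\nu(\alpha+\tau)=\Av_{u\in L_1}\Av_{w\in L_1'}\,C(u,w)\,\e(\tau(uw)),$$
where
$$C(u,w)=\Av_{x\in L_0}\Av_{y\in L_0'}\,\e\big(\alpha((x+u)(y+w))\big).$$
Lemma \ref{nu} gives, uniformly in $u$ and $w$,
$$|C(u,w)|\leq\nu(\alpha|_{L_0\times L_0'})\ll\nu(p^2\alpha).$$
By Parseval's identity, the integral over $K_p^0$ is
$$\ll Y^{-4\deg p}\,\nu(p^2\alpha)^2\sum_{uw=u'w'}\exp\big(-\pi(|u|^2+|w|^2+|u'|^2+|w'|^2)/B^2\big),$$
the equation being taken in $k_p$. By the divisor bound in this number field, the equation has $\ll Z^{2[k_p:\Q]+\eps}$ solutions of size at most $Z$, for $Z\geq1$. Here the units contribute a power of $\log(2Z)$, and there are $\ll Z^{2[k_p:\Q]}$ solutions with $uw=0$. The last sum is therefore $\ll Y^{2\deg p+\eps}$.
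\end{proof}

\begin{prop}\label{hua}
For $N\geq0$ we have $\int_{\T_N}\nu(\alpha)^4\,d\alpha\ll Y^{-2(N+1)+\eps}$.
\end{prop}

\begin{proof}
Put $J_N=\int_{\T_N}\nu(\alpha)^2\nu(T_0\alpha)^2\,d\alpha$, so that $J_{-1}=1$. The second factor is invariant under $K_{T_0}$. Integrating first over this subgroup, we get from Lemma \ref{step}
$$J_N\ll Y^{-2+\eps}\int_{\T_{N-1}}\nu(T_0\beta)^2\nu(\beta)^2\,d\beta=Y^{-2+\eps}J_{N-1}.$$
Thus $J_N\ll Y^{-2(N+1)+\eps}$. Finally $\nu(\alpha)\ll\nu(T_0\alpha)$ by Lemma \ref{mono}.
\end{proof}

We now insert coefficients $a_i$. A direct use of H\"older's inequality would lose a power of $Y$, since $a_i\alpha$ has fewer coordinates than $\alpha$. We recover the missing coordinates at the zeros of the $a_i$, and pay for them by a small increase in the exponent.

\begin{prop}\label{meanvalue}
Let $a_1,\dots,a_m$ be nonzero squarefree binary forms, at most $m/2$ of which vanish at any closed point of $\P^1_k$. For each closed point where some $a_i$ vanishes, choose an irreducible binary form $p$ defining it, and let $\Pi$ be the product of these forms. If $N\geq21\deg\Pi$, then
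$$\int_{\T_N}\prod_{i=1}^m\nu(a_i\alpha)^{40/(9m)}\,d\alpha\ll Y^{-2(N+1)+\eps}.$$
\end{prop}

\begin{proof}
By the hypothesis, we can choose subproducts $b_1,\dots,b_{2m}$ of $\Pi$ such that $a_i$ divides $b_i$ and $b_{m+i}$ over $k$, and such that each $p$ occurs in exactly $m$ of them. Put
$$F(\alpha)=\prod_{i=1}^{2m}\nu(b_i\alpha)^{2/m}.$$
For a suitable integer $c>0$, Lemma \ref{mono} gives $\prod_{i=1}^m\nu(a_i\alpha)^{4/m}\ll F(c\alpha)$. Multiplication by $c$ preserves the measure, so it suffices to bound $\int F^{10/9}$.

Fix one of the forms $p$. Write $F(\alpha)=F_0(\alpha)F_1(p\alpha)$, where each of $F_0(\beta)$ and $F_1(\beta)$ is a product of $m$ factors $\nu(g\beta)^{2/m}$ with $g$ coprime to $p$. H\"older's inequality and Lemma \ref{step} give, for $i=0,1$,
$$\int_{K_p}F_i(\beta+\tau)\,d\tau\ll Y^{-2\deg p+\eps}F_i(p^2\beta).$$
We integrate $F$ over $K_{p^2}$ in two stages, using \eqref{kernels}. The first stage replaces $F_0(\alpha)$ by $F_0(p^2\alpha)$. The second replaces $F_1(p\alpha)$ by $F_1(p^3\alpha)$. At each stage the other factor is constant. Hence
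$$\int_{K_{p^2}}F(\alpha+\tau)\,d\tau\ll Y^{-4\deg p+\eps}F(p^2\alpha).$$
Repeating this for all $p$, we find for $1\leq j\leq9$
\begin{equation}\label{layers}
\int_{K_{\Pi^{2j}}}F(\alpha+\tau)\,d\tau\ll Y^{-4j\deg\Pi+\eps}F(\Pi^{2j}\alpha).
\end{equation}
The bound on $N$ ensures the degree condition of Lemma \ref{step} throughout.

By Lemma \ref{mono} we have $F(\Pi^{2j-2}\alpha)\ll\nu(\Pi^{2j}\alpha)^4$. The function $F$ is positive. Using \eqref{layers}, and then Proposition \ref{hua} in degree $N'=N-2j\deg\Pi$, we get
\begin{align*}
\int_{\T_N}F(\alpha)\frac{F(\Pi^{2j-2}\alpha)}{F(\Pi^{2j}\alpha)}\,d\alpha
&\ll\int_{\T_N}F(\alpha)\frac{\nu(\Pi^{2j}\alpha)^4}{F(\Pi^{2j}\alpha)}\,d\alpha\\
&\ll Y^{-4j\deg\Pi+\eps}\int_{\T_{N'}}\nu(\beta)^4\,d\beta\ \ll\ Y^{-2(N+1)+\eps}.
\end{align*}
The geometric mean of the nine integrands on the left is
$$F(\alpha)^{10/9}F(\Pi^{18}\alpha)^{-1/9}\gg F(\alpha)^{10/9},$$
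since $F\ll1$. It is at most their arithmetic mean, and the proposition follows.
\end{proof}

\section{Quadratic forms over $k(t)$}\label{forms}

Let $k$ and $q$ satisfy the hypotheses of Theorem \ref{isotropy}.

\subsection{A model over the projective line}

Diagonalise $q$ as $\sum c_ix_i^2$, with $c_i\in k(t)^*$. Let $D$ be the reduced divisor of the closed points of $\P^1_k$ where more than $m/2$ of the $c_i$ have odd valuation. Let $\cL_i\subset k(t)$ be the invertible sheaf of functions $x$ such that $c_ix^2$ lies in $\cO(D)$. The map $c_i:\cL_i^{\otimes2}\to\cO(D)$ has only simple zeros. At any closed point, at most $m/2$ of these maps vanish.

Let $\cE\subset k(t)^m$ be a vector bundle containing $\bigoplus\cL_i$, maximal among those on which $q$ takes values in $\cO(D)$. It exists, because all these bundles lie in the $q$-dual of $\bigoplus\cL_i$. We identify $\cO(D)$ with $\cO(l)$, where $l=\deg D$.

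Over the completed local ring at a closed point, with uniformiser $\varpi$, the form on $\cE$ can be written
\begin{equation}\label{jordan}
q_0\perp\varpi q_1,\qquad q_0,\ q_1\ \text{unimodular},
\end{equation}
with $q_1$ anisotropic modulo $\varpi$. Indeed, otherwise we could enlarge $\cE$ by a vector $\varpi^{-1}x$. Hypothesis (a) then shows that $q_0$ is isotropic modulo $\varpi$. The rank of $q_0$ is at least $m/2$, hence at least $5$. Let $\Delta$ be the reduced divisor of the points where $q_1$ has positive rank.

For each integer $j$, we have a system of quadratic forms over $k$
$$\mathbf q_j:H^0(\cE(j))\to H^0(\cO(l+2j)).$$
For large $j$ it has $mj+O(1)$ variables and $2j+O(1)$ equations.

\subsection{Local zeros}

\begin{prop}\label{local}
For all sufficiently large $j$, the system $\mathbf q_j$ has a nonsingular zero over every completion $k_v$.
\end{prop}

\begin{proof}
We work on $\P^1_{k_v}$. In this proof, the words bounded and large, and the symbol $O(1)$, are meant uniformly in $v$.

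\emph{An isotropic section of bounded degree.} Fix $j_1$ such that $\mathbf q_{j_1}$ has more than four times as many variables as equations. By Theorem \ref{padic} (i), it has a nontrivial zero over almost all $k_v$. At the finitely many remaining places, $q$ is isotropic over $k_v(t)$, by Theorem \ref{padic} (ii), hypothesis (b), or Tsen's theorem. After division by the common zeros, we obtain a nowhere vanishing isotropic section $x_0$ of $\cE(i_0)$, with $i_0$ bounded.

\emph{A section avoiding the singular points of the fibres.} We claim that there is an isotropic section $x_1$ of $\cE(i)$, with $i$ bounded, such that $\langle x_1,\cdot\rangle$ vanishes nowhere. If $\Delta$ is empty we take $x_0$.

Otherwise, let $P$ be a closed point of $\Delta_{k_v}$, and consider \eqref{jordan} at $P$. The isotropic vectors $w$ with $\langle w,\cdot\rangle\not\equiv0\pmod\varpi$ generate the completed stalk of $\cE$. Indeed, the nonsingular zeros of the reduced form span the fibre, since $q_0$ is isotropic, and they lift by Hensel's lemma. As $\langle x_0,\cdot\rangle\not\equiv0\pmod{\varpi^2}$, one of these vectors, say $w_P$, satisfies $\langle x_0,w_P\rangle\not\equiv0\pmod{\varpi^2}$.

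Choose a section $z$ of a bounded twist of $\cE$ with $z\equiv w_P\pmod{\varpi^2}$ for all $P$, in local trivialisations. The section $q(z)x_0-2\langle x_0,z\rangle z$ is isotropic. At $P$, the function $q(z)$ has valuation at least $2$, and $\langle x_0,z\rangle$ has valuation at most $1$. After division by the common zeros, we get a nowhere vanishing section $x_1$ whose value at each $P$ is proportional to that of $w_P$. Since the form is nondegenerate outside $\Delta$, the claim follows.

\emph{A nonsingular zero in every large degree.} Write $j=l+i+2h-\kappa$ with $\kappa\in\{0,1\}$. Then $h=j/2+O(1)$, and we may assume that $\cE(h-1)$ is generated by its sections.

If $\kappa=0$, put $\ell=1$ and let $z$ be a general section of $\cE(h)$.

If $\kappa=1$, choose $\lambda\in\P^1(k_v)$ outside $\Delta$ such that the form on the fibre at $\lambda$ contains $2H$. This is possible by hypothesis (b) when $v$ is real, and automatic otherwise. There is then an isotropic vector $w$ in this fibre, orthogonal to $x_1(\lambda)$ and independent of it. Let $\ell$ be a linear form vanishing at $\lambda$, and let $z$ be general among the sections of $\cE(h)$ with $z(\lambda)=w$.

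In both cases put $A=q(z)/\ell$ and $C=\langle x_1,z\rangle/\ell$. We have:

(1) The map $(\langle x_1,\cdot\rangle,\langle z,\cdot\rangle):\cE\to\cO(l+i)\oplus\cO(l+h)$ is surjective.

(2) The forms $A$ and $C$ have no common zero.

Indeed, at a geometric point where $\ell\neq0$, the value of $z$ is unconstrained. The form has rank at least $5$ there, so the failure of (1) or of (2) at that point is a condition of codimension at least $2$. As the point moves on a curve, a general $z$ avoids all these conditions. At $\lambda$, property (1) holds by the choice of $w$, and $C(\lambda)\neq0$ because the first derivative of $z$ is unconstrained.

The section $x=Ax_1-2Cz$ of $\cE(j)$ is isotropic. The differential of $\mathbf q_j$ at $x$ is twice the composite map
$$H^0(\cE(j))\to H^0(\cO(l+i+j))\oplus H^0(\cO(l+h+j))\xrightarrow{(A,-2C)}H^0(\cO(l+2j)).$$
By (2), the second arrow comes from a surjection of sheaves with kernel $\cO(l+i+h)$. It is therefore surjective for large $j$. Let $\cK$ be the kernel of the map in (1). It has degree $-h+O(1)$. It is a direct sum of line bundles whose degrees are bounded above, since $\cK\subset\cE$. Each of them thus has degree at least $-h-O(1)$. So $H^1(\cK(j))=0$ for large $j$, and the first arrow is surjective as well.
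\end{proof}

\subsection{The global argument}

\begin{proof}[Proof of Theorem \ref{isotropy}]
Fix a large $j$ and put $N=l+2j$. Identify $\cL_i(j)$ with $\cO(d_i)$. On $\bigoplus H^0(\cO(d_i))$, the map $\mathbf q_j$ is $\sum a_ix_i^2$. Here $a_i\in k[T_0,T_1]$ is squarefree of degree $N-2d_i$, and its zeros do not depend on $j$. At most $m/2$ of the $a_i$ vanish at any closed point.

Choose a $\Z$-lattice $L$ in the $\Q$-vector space $H^0(\cE(j))$ with $\mathbf q_j(L)\subset P_N$. We view $\mathbf q_j:L\to P_N$ as a system of $R=[k:\Q](N+1)$ quadratic forms over $\Z$, in more than $2R$ variables. By Proposition \ref{local}, it has a nonsingular zero over $\R$ and over every $\Q_p$. For $\alpha\in\T_N$, let $S(\alpha)=\Av_{x\in L}\,\e(\alpha(\mathbf q_j(x)))$.

Let $c>0$ be an integer such that $L$ contains $\bigoplus cP_{d_i}$ and the forms $a_i'=2c^2a_i$ have integral coefficients. The polar form of $\alpha\circ\mathbf q_j$ pulls back to $\sum\alpha(a_i'x_iy_i)$ on $\bigoplus P_{d_i}$. Lemma \ref{nu} (iv) and (ii) give
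$$|S(\alpha)|^2\ll\prod_{i=1}^m\nu(a_i'\alpha).$$
Put $\theta=80/(9m)$. As $j$ is large, Proposition \ref{meanvalue} applies and yields
$$\int_{\T_N}|S(\alpha)|^\theta\,d\alpha\ll Y^{-2(N+1)+\eps}\ll B^{-2R+\eps}.$$
Since $m\geq9$, we have $\theta\leq80/81<1$. By Proposition \ref{circle}, the bundle $\cE(j)$ has a nonzero isotropic section over $k$. So $q$ is isotropic over $k(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uinv}]
Let $q$ be a form of rank at least $9$ over $k(t)$. At each closed point, one of its two residue forms has rank at least $5$. This residue form is isotropic by the Hasse--Minkowski theorem, since the residue field is a totally imaginary number field. So (a) holds by Hensel's lemma, and (b) is empty. Theorem \ref{isotropy} gives $u(k(t))\leq8$. If $\varphi$ is an anisotropic form of rank $4$ over $k$, then $\varphi\perp t\varphi$ is anisotropic. This proves (i).

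For a finite extension $E/F$, Leep \cite{Le84} proved that $u(E)\leq\frac12([E:F]+1)u(F)$. This gives (ii).

By (i), any quadratic form in at least $2r+9$ variables over $k(t)$, degenerate or not, vanishes on a subspace of dimension $r+1$. Proposition \ref{amer} then gives (iii).
\end{proof}

\begin{rmk}
The condition on specialisations in (b) cannot be omitted. Let $k=\Q(\sqrt2)$ and $m\geq9$, and consider
$$x_1^2+\dots+x_{m-2}^2+\sqrt2\,y^2-\sqrt2\,(1+t^2)z^2.$$
This form satisfies (a), and it is isotropic over $k_v(t)$ at both real places. A zero over $k(t)$ would give binary forms without common root, with $y$ of some degree $d$ and $z$ of degree $d-1$. At one real place $z$ could have no real root, and at the other $y$ could have none. Both $d$ and $d-1$ would then be even.
\end{rmk}

\section{Smooth complete intersections in $\P^n_k$}\label{pencils}

\begin{proof}[Proof of Theorem \ref{main}]
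Let $X$ be given by $f=g=0$, and suppose that $X$ contains no $\P^r_k$. By Proposition \ref{amer} we have
$$f+tg\simeq sH\perp q$$
over $k(t)$, with $s\leq r$ and $q$ anisotropic. The rank of $q$ is $m=n+1-2s\geq9$. We check the hypotheses of Theorem \ref{isotropy}.

Let $P$ be a closed point of $\P^1_k$, and let $\varphi$ be the nondegenerate part of the corresponding form of the pencil, over the number field $k(P)$. It has rank at least $n\geq2r+8$, so it contains $(r+1)H$ at every finite or complex place. At a real place, $X$ contains a linear space of dimension $r$. By Proposition \ref{pencil} (i), this space avoids the vertex of the quadric, if there is one. So $\varphi$ contains $(r+1)H$ at the real places too. By the Hasse--Minkowski theorem and Witt cancellation, $\varphi$ contains $(r+1)H$ over $k(P)$. By Hensel's lemma, so does $f+tg$ over the completion of $k(t)$ at $P$. As $s\leq r$, the form $q$ is isotropic over this completion. This is (a).

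Let $v$ be a real place. Then $f+tg$ contains $(r+1)H$ over $k_v(t)$, so $q$ is isotropic over that field. By Proposition \ref{pencil} (ii), the form $f+\lambda g$ contains $\lfloor(n+1)/2\rfloor H$ for all $\lambda$ in some interval. For all but finitely many of these $\lambda$, the specialisation of $q$ contains $\lfloor m/2\rfloor H$, hence $2H$. This is (b).

By Theorem \ref{isotropy} the form $q$ is isotropic, a contradiction.
\end{proof}

\begin{prop}\label{sharp}
Let $k$ be a number field and $r\geq0$. There is a smooth complete intersection of two quadrics in $\P^{2r+7}_k$ which contains a $\P^r_{k_v}$ for every real place $v$, but contains no $\P^r_k$.
\end{prop}

\begin{proof}
Let $w$ be a finite place and $\varphi$ an anisotropic form of rank $4$ over $k_w$. In $2r+8$ variables, put
$$f_w=\varphi(x_1,\dots,x_4)+\sum_{i=1}^ry_iz_i,\qquad g_w=\varphi(x_5,\dots,x_8).$$
The form $f_w+tg_w$ has Witt index $r$. So $f_w=g_w=0$ contains no $\P^r_{k_w}$. By compactness of the Grassmannian, the same holds for all nearby pairs of forms.

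At each real place, take a general pair of forms vanishing on a fixed $\P^r$. It defines a smooth complete intersection, on which this linear space is unobstructed \cite[proof of Lemma~A.3]{CT24}. All nearby pairs therefore vanish on some $\P^r$. By weak approximation, we find a pair over $k$ which defines a smooth complete intersection and is close to all these local pairs.
\end{proof}

\begin{rmk}
To reach $n=2r+7$ for all $r$ along these lines, one would have to treat forms of rank $8$. Using $J$ terms instead of nine in the proof of Proposition \ref{meanvalue} gives the exponent $\theta=8(1+1/J)/m$, for large $N$. For $m=8$ this is never smaller than $1$, so the argument stops at rank $9$.
\end{rmk}

\end{document}
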